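\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\hh}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\sO}{\mathcal O}
\newcommand{\cc}{\mathfrak c}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\flux}{flux}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\covol}{covol}
\newcommand{\topic}[1]{\medskip\noindent\emph{#1}\ }

\title{A reciprocity law for curves on Hilbert modular surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G35, 11F41 (primary), 32G15, 37D40 (secondary)}

\begin{document}

\begin{abstract}
We prove that the two bundles of eigenforms on a complete family of complex
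abelian surfaces with real multiplication have the same degree. This is a
special case of a reciprocity law, valid for every algebraic curve on a Hilbert
modular surface, which expresses the difference of the degrees as a sum of local
terms at any one cusp. We also treat compact hypersurfaces in higher dimensions,
and we obtain a formula for the Galois conjugate Lyapunov exponent of a
Teichm\"uller curve with quadratic trace field.
\end{abstract}

\maketitle

\section{Introduction}

The degree of the Hodge bundle is the basic numerical invariant of a
one-parameter family of abelian varieties. In arithmetic it is a height, and in
dynamics it is a sum of Lyapunov exponents. Real multiplication splits the Hodge
bundle into bundles of eigenforms, and one can ask how the degree is shared among
them. In this paper we answer that question for complex abelian surfaces.

Let $K$ be a real quadratic field, let $\Gamma\subset\PSL_2(K)$ be commensurable
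with $\PSL_2(\sO_K)$, and let $X=\Gamma\backslash\hh^2$. Write
$\omega_j=dx_j\wedge dy_j/y_j^2$ for the area forms of the two factors. By a
\emph{curve on $X$} we mean a quotient $C=\Lambda\backslash\hh$ by a lattice in
$\PSL_2(\R)$, together with a homomorphism $\rho:\Lambda\to\Gamma$ and a
nonconstant $\rho$-equivariant holomorphic map $F=(f_1,f_2):\hh\to\hh^2$. Its
\emph{degrees} are
\[ d_j=\int_C F^*\omega_j. \]
They are finite by the Schwarz lemma, and the $j$th bundle of eigenforms has
degree $d_j/4\pi$.

McMullen proved that if $C$ is compact and $f_1$ is an isometry, then so is $f_2$
\cite{Mc2}. In terms of degrees, $d_1=\area(C)$ implies $d_2=\area(C)$. We show
that the hypothesis on $f_1$ is not needed for equality.

\begin{theorem}\label{thm:equal}
Every compact curve on $X$ satisfies $d_1=d_2$. The same holds for every curve
that fails to enter at least one cusp of $X$.
\end{theorem}

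\noindent Thus, on a family of abelian surfaces with real multiplication over a
complete complex curve, the two bundles of eigenforms have equal degree. The
analogous statement is false for compact quotients of $\hh^2$, and it is false in
positive characteristic (Remark \ref{rmk:false}).

\topic{Curves with ends.}
In general, $d_1-d_2$ is accounted for by the ends of $C$. Place a cusp of $X$ at
$(\infty,\infty)$. The translations in its stabilizer form a lattice
$M\subset\R^2$, and the linear parts are generated by $(u,u^{-1})$ for some $u>1$.
Suppose that an end $p$ of $C$ enters this cusp, and choose a coordinate $\tau$ on
$\hh$ in which the stabilizer of $p$ is generated by $\tau\mapsto\tau+1$. Then
$F(\tau)=\alpha\tau+w+o(1)$ as $\im\tau\to\infty$, where $\alpha\in M$ and
$w\in\mathbb C^2$. We set
\begin{equation}\label{eqn:flux}
\flux(p)=\frac{\alpha_1\im w_2-\alpha_2\im w_1}{\covol(M)\,\log u}.
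\end{equation}
Let $V=\int_X\omega_1\wedge\omega_2$.

\begin{theorem}\label{thm:law}
For every curve $C$ on $X$ and every cusp $\cc$ of $X$,
\[ d_1-d_2=V\sum_{p\to\cc}\flux(p), \]
where the sum is over the ends of $C$ that enter $\cc$.
\end{theorem}

\noindent In particular, all cusps of $X$ receive the same total flux. Theorem
\ref{thm:equal} is the case of an empty sum.

\topic{Example for discriminant $5$.}
The Teichm\"uller curve of the regular pentagon is the $(2,5,\infty)$ orbifold. It
has $d_1=3\pi/5$ and lies on a Hilbert modular surface with $V=4\pi^2/15$. From the
stable curve at its only end we compute in Section \ref{sec:teich} that the flux
is $3/2\pi$. Theorem \ref{thm:law} gives
\[ d_2=\frac{3\pi}5-\frac{4\pi^2}{15}\cdot\frac3{2\pi}=\frac\pi5, \]
in agreement with the known Lyapunov exponent $d_2/d_1=1/3$. The same formula
applies to every Teichm\"uller curve with quadratic trace field, in any genus
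(Corollary \ref{cor:ly}).

\topic{Higher dimensions.}
Now let $K$ be totally real of degree $n\ge2$, and let $X=\Gamma\backslash\hh^n$
with $\Gamma$ as before. A compact hypersurface $Z\subset X$ has $n$ degrees
$e_j(Z)=\int_Z\bigwedge_{k\ne j}\omega_k$.

\begin{theorem}\label{thm:hyp}
Every compact hypersurface $Z\subset X$ satisfies $e_1(Z)=\dots=e_n(Z)$.
\end{theorem}

\noindent For curves, equality of degrees is special to dimension two.

\begin{theorem}\label{thm:sharp}
Suppose that $n\ge3$, and let $r_1,\dots,r_n$ be positive integers with
$(n-1)r_j<r_1+\dots+r_n$ for all $j$. Then $X$ carries a compact curve with
$(d_1:\dots:d_n)=(r_1:\dots:r_n)$.
\end{theorem}

\noindent We do not determine the full set of ratios that occur when $n\ge3$.

\topic{Prior work on degrees of eigenform bundles.}
For the Teichm\"uller curves in genus two, the ratio $d_2/d_1$ was computed by
Bainbridge \cite{Ba} and by Bouw and M\"oller \cite{BM}. M\"oller \cite{Mo2} and
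M\"oller and Zagier \cite{MZ} compute such ratios by finding modular forms that
vanish on the curves. Theorem \ref{thm:law} requires no equation for the curve.
McMullen's theorem is proved by descent on a height, using the fact that $f_2$
contracts when $f_1$ is an isometry. For a general curve neither map dominates the
other, and we replace the descent by an integral identity.

The differential forms we use come from Eisenstein cohomology. Harder \cite{Ha} and
Caspar \cite{Ca} showed that the class of $\omega_1-\omega_2$ lies in a nonsplit
extension of Hodge structures governed by the units of $K$; see \cite{Si} for
higher dimensions. That extension is the Hodge-theoretic counterpart of the
logarithm in Equation \ref{eqn:flux}. For $n\ge3$, Theorem \ref{thm:hyp} is also
closely related to Freitag's classification of automorphy factors \cite{Fr1},
which does not extend to $n=2$. Our proofs use none of these results. Keel and
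Sadun \cite{KS} found another restriction on complete families of abelian
varieties that holds only in characteristic zero.

\topic{Outline.}
Section \ref{sec:back} fixes notation for cusps and describes the ends of curves.
In Section \ref{sec:prim} we attach to each point of $\PP^1(K)$ a primitive for a
multiple of $\omega_1-\omega_2$. Section \ref{sec:eis} contains the estimates
needed to sum these primitives. We prove Theorems \ref{thm:hyp} and
\ref{thm:sharp} in Section \ref{sec:compact}, and Theorems \ref{thm:equal} and
\ref{thm:law} in Section \ref{sec:law}. Section \ref{sec:teich} treats
Teichm\"uller curves.

\section{Background}\label{sec:back}

In this section $K$ is totally real of degree $n\ge2$. The facts we quote about
Hilbert modular groups can be found in the first chapters of \cite{Fr2} and
\cite{vdG}.

\topic{Cusps.}
Give $\hh^n$ the product hyperbolic metric. Its volume form is
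$\omega_1\wedge\dots\wedge\omega_n$, and its Laplacian is
$\Delta=\sum y_j^2(\partial_{x_j}^2+\partial_{y_j}^2)$. The orbifold $X$ has finite
volume $V$. Its \emph{cusps} are the finitely many orbits of $\Gamma$ on
$\PP^1(K)$.

For $\xi\in\PP^1(K)$, we call coordinates $z_j=x_j+iy_j$ on $\hh^n$ \emph{adapted
to $\xi$} if they come from an element of $\PSL_2(\R)^n$ sending $\xi$ to
$(\infty,\dots,\infty)$. Two adapted systems differ by maps
$z_j\mapsto a_jz_j+b_j$ with $a_j>0$ and $b_j\in\R$. The stabilizer $\Gamma_\xi$
acts by such maps with $\prod a_j=1$, and it acts cocompactly on each level set of
$y_1\cdots y_n$.

\topic{Heights.}
Let $H_\xi$ be the constant multiple of $y_1\cdots y_n$ for which
\begin{equation}\label{eqn:norm}
\operatorname{vol}\big(\Gamma_\xi\backslash\{H_\xi>T\}\big)=1/T
\qquad\text{for all }T>0.
\end{equation}
Then $H_{\gamma\xi}(\gamma z)=H_\xi(z)$ for $\gamma\in\Gamma$. When $n=2$,
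integrating over a fundamental domain for $\Gamma_\xi$ gives
\begin{equation}\label{eqn:H2}
H_\xi=\frac{y_1y_2}{\covol(M)\log u}.
\end{equation}
By reduction theory, there is a $T_0$ such that the sets $\{H_\xi>T_0\}$,
$\xi\in\PP^1(K)$, are pairwise disjoint. Moreover, for each $T$, the part of $X$
where $H_\xi\le T$ for all $\xi$ is compact.

We will use two further observations. First, $|d\log H_\xi|=\sqrt n$, so
\begin{equation}\label{eqn:harnack}
H_\xi(z)^s\le e^{2\sqrt n\,\operatorname{dist}(z,z')}H_\xi(z')^s
\qquad(1\le s\le2).
\end{equation}
Second, the cross-sections $\Gamma_\xi\backslash\{H_\xi=T\}$ with $T\ge T_0$ have
bounded diameter. Indeed, for $t\ge1$ the map $(x,y)\mapsto(x,ty)$ commutes with
$\Gamma_\xi$ and does not increase lengths.

\topic{Ends of curves.}
Let $n=2$ and let $C$ be a curve on $X$. Fix an end $p$ of $C$ whose stabilizer is
generated by $\gamma:\tau\mapsto\tau+1$, and put $q=e^{2\pi i\tau}$. By the Schwarz
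lemma, $\rho(\gamma)$ has translation length zero on each factor. There are two
cases.

If $\rho(\gamma)$ is trivial or elliptic, it has finite order $N$. In the bidisk
model, $F$ is then a bounded holomorphic function of $q^{1/N}$. By the maximum
principle it converges to a point of $\hh^2$ as $q\to0$.

Otherwise $\rho(\gamma)$ is parabolic. It fixes a unique $\xi_p\in\PP^1(K)$, and we
say that $p$ \emph{enters} the cusp $\Gamma\xi_p$. In coordinates adapted to
$\xi_p$, the element $\rho(\gamma)$ is translation by a vector $\alpha$ with both
entries nonzero. The function $\exp(2\pi if_j/|\alpha_j|)$ is a holomorphic map
from the punctured $q$-disk to the punctured disk, with winding number
$\operatorname{sign}\alpha_j$. Being bounded, it extends over $q=0$. Hence
$\alpha_j>0$ and the extension has a simple zero, which gives
\begin{equation}\label{eqn:end}
f_j(\tau)=\alpha_j\tau+w_j+O(q),\qquad f_j'(\tau)=\alpha_j+O(q).
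\end{equation}

\section{Primitives attached to a cusp}\label{sec:prim}

This section contains the only step that distinguishes holomorphic maps from
arbitrary Lipschitz maps. Put $\Omega=\omega_3\wedge\dots\wedge\omega_n$, with
$\Omega=1$ when $n=2$. In coordinates adapted to $\xi$, define
\[
\delta=(\omega_1-\omega_2)\wedge\Omega,\qquad
\beta_\xi=\Big(\frac{dx_1}{y_1}-\frac{dx_2}{y_2}\Big)\wedge\Omega.
\]
The form $\beta_\xi$ does not depend on the choice of adapted coordinates. It
follows that $\gamma^*\beta_{\gamma\xi}=\beta_\xi$ for $\gamma\in\Gamma$.

\begin{proposition}\label{prop:prim}
Let $F$ be a holomorphic map from a complex manifold of dimension $n-1$ to
$\hh^n$. For all real $s$,
\[ d\,F^*(H_\xi^s\beta_\xi)=(1-s)\,F^*(H_\xi^s\,\delta). \]
\end{proposition}

\begin{proof}
Since $d(dx_j/y_j)=\omega_j$, we have $d\beta_\xi=\delta$. Since
$dy_k\wedge\Omega=0$ for $k\ge3$, we also have
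\begin{align*}
d\log H_\xi\wedge\beta_\xi
&=\Big(\frac{dy_1}{y_1}+\frac{dy_2}{y_2}\Big)\wedge
  \Big(\frac{dx_1}{y_1}-\frac{dx_2}{y_2}\Big)\wedge\Omega\\
&=-\delta-\frac{dx_1\wedge dy_2+dy_1\wedge dx_2}{y_1y_2}\wedge\Omega.
\end{align*}
The last numerator is $\im(dz_1\wedge dz_2)$. The last term is therefore a sum of
forms of types $(n,n-2)$ and $(n-2,n)$, and both pull back to zero under $F$.
\end{proof}

For $n=2$ and $s=1$, the proposition says that $F^*(H_\xi\beta_\xi)$ is a closed
one-form on $\hh$. The flux is one of its periods.

\begin{proposition}\label{prop:period}
Let $n=2$ and let $p$ be an end of $C$ that enters a cusp. For every $Y>0$,
\[ \int_{iY}^{iY+1}F^*(H_{\xi_p}\beta_{\xi_p})=\flux(p). \]
\end{proposition}

\begin{proof}
The form is closed and invariant under $\tau\mapsto\tau+1$, so the integral does
not depend on $Y$. By Equation \ref{eqn:H2},
\[ H_{\xi_p}\beta_{\xi_p}=\frac{y_2\,dx_1-y_1\,dx_2}{\covol(M)\log u}. \]
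By Equation \ref{eqn:end}, the integral of the numerator is
\[ \alpha_1(\alpha_2Y+\im w_2)-\alpha_2(\alpha_1Y+\im w_1)+O(Ye^{-2\pi Y}). \]
Now let $Y\to\infty$.
\end{proof}

\noindent In particular, $\flux(p)$ is independent of the coordinates used in
Equation \ref{eqn:flux}.

\section{Eisenstein series}\label{sec:eis}

Fix a cusp $\cc\subset\PP^1(K)$. For $1<s\le2$, set
\[ E_s=\sum_{\xi\in\cc}H_\xi^s,\qquad B_s=\sum_{\xi\in\cc}H_\xi^s\beta_\xi. \]
Let $E_s^0(z)$ be the sum of those terms of $E_s(z)$ for which $H_\xi(z)\le T_0$.
At most one term is omitted. The next proposition is classical. We include a proof
because we need the bound in (a) to be uniform in both $z$ and $s$.

\begin{proposition}\label{prop:eis}
The series $E_s$ converges locally uniformly, and:
\begin{enumerate}
\item[(a)] $(s-1)E_s^0(z)$ is bounded for $z\in\hh^n$ and $1<s\le2$;
\item[(b)] $(s-1)E_s\to1/V$ locally uniformly as $s\to1$.
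\end{enumerate}
\end{proposition}

\begin{proof}
Unfolding and using Equation \ref{eqn:norm}, we get
\begin{equation}\label{eqn:mass}
\int_XE_s^0=\int_0^{T_0}T^{s-2}\,dT=\frac{T_0^{s-1}}{s-1}.
\end{equation}
Together with Equation \ref{eqn:harnack}, this shows that $E_s$ converges locally
uniformly, and that $(s-1)E_s$ is bounded on compact sets uniformly in $s$.

To prove (a), it remains to treat the region $\{H_\eta\ge2T_0\}$ for one $\eta$ in
each cusp of $X$. On $\{H_\eta>T_0\}$, the function $E_s^0$ is the sum of the
$H_\xi^s$ with $\xi\in\cc$ and $\xi\ne\eta$. It is $\Gamma_\eta$-invariant and
satisfies $\Delta E_s^0=ns(s-1)E_s^0$. Let $m(T)$ be its average over the
cross-section $\Gamma_\eta\backslash\{H_\eta=T\}$.

For any test function $\psi$ on $(T_0,\infty)$ we have
$\Delta(\psi\circ H_\eta)=nH_\eta^2\,\psi''\circ H_\eta$. Integrating against
$E_s^0$ and using Equation \ref{eqn:norm}, we find that $T^2m''=s(s-1)m$. Thus
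$m=aT^s+bT^{1-s}$. By Equation \ref{eqn:mass}, $m(T)T^{-2}$ is integrable at
infinity, so $a=0$ and $m$ is nonincreasing. The cross-sections have bounded
diameter. Hence Equation \ref{eqn:harnack} bounds $E_s^0$ on $\{H_\eta\ge2T_0\}$ by
a fixed multiple of $m(2T_0)$. This is $O(1/(s-1))$ by the bound on compact sets.

For (b), note that the functions $(s-1)E_s$ are locally equicontinuous by Equation
\ref{eqn:harnack}. Let $\varphi$ be a limit along a sequence $s\to1$. Then
$\varphi$ is a harmonic function on $X$. It is also the pointwise limit of
$(s-1)E_s^0$. By (a) it is bounded, and by Equation \ref{eqn:mass} and dominated
convergence, $\int_X\varphi=1$.

The gradient of $\varphi$ is bounded as well, by Equation \ref{eqn:harnack}. Choose
compactly supported $1$-Lipschitz functions $\chi_k:X\to[0,1]$ equal to $1$ on an
exhausting sequence of compact sets. Since $X$ has finite volume,
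\[
\int_X\chi_k|\nabla\varphi|^2
=-\int_X\varphi\,\langle\nabla\chi_k,\nabla\varphi\rangle\longrightarrow0.
\]
So $\varphi$ is constant, and $\varphi=1/V$.
\end{proof}

By homogeneity, each covariant derivative of $H_\xi^s\beta_\xi$ is bounded by a
constant multiple of $H_\xi^s$, with a constant independent of $\xi$. Therefore
$B_s$ is a smooth $\Gamma$-invariant form, and it can be differentiated term by
term. For $F$ as in Proposition \ref{prop:prim} we obtain
\begin{equation}\label{eqn:dB}
d\,F^*B_s=-(s-1)\,F^*(E_s\,\delta).
\end{equation}

\section{Compact subvarieties}\label{sec:compact}

We first treat the compact case, where there are no boundary terms. The statements
are unchanged when $\Gamma$ is replaced by a subgroup of finite index, so in this
section we take $\Gamma$ to be torsion free.

\begin{proof}[Proof of Theorem \ref{thm:hyp}]
Let $F:Z'\to Z$ be a resolution of singularities. By Equation \ref{eqn:dB} and
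Stokes' theorem,
\[ \int_{Z'}F^*\big((s-1)E_s\,\delta\big)=0\qquad(1<s\le2). \]
Let $s\to1$. Proposition \ref{prop:eis}(b) gives $\int_Z\delta=0$, that is,
$e_2(Z)=e_1(Z)$. The same argument applies to any pair of indices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $N_j$ be the line bundle on $X$ spanned locally by $dz_j$. Its Chern form is
$\omega_j/2\pi$. By the theorem of Baily and Borel \cite{BB}, a power of
$N_1\otimes\dots\otimes N_n$ embeds $X$ as the complement of finitely many points
in a projective variety. A general hyperplane section $Z$ is therefore a compact
hypersurface in $X$. Cutting $Z$ by $n-3$ further general hyperplanes gives a
smooth connected projective surface $S\subset X$.

For $j\ne k$ we have
\[ \int_S\omega_j\wedge\omega_k=\kappa\sum_{l\ne j,k}e_l(Z), \]
where $\kappa>0$ does not depend on $j$ and $k$. By Theorem \ref{thm:hyp}, these
numbers are all equal. They are positive because $\sum\omega_j$ is a K\"ahler form.

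Put $a_j=\sum_kr_k-(n-1)r_j>0$. The bundle $\bigotimes N_j^{a_j}$ has positive
curvature, so it is ample on $S$. Let $C$ be a smooth connected curve cut out by a
section of a power of this bundle. Then $d_j$ is proportional to
$\sum_{k\ne j}a_k=(n-1)r_j$.
\end{proof}

\begin{remark}\label{rmk:false}
On a smooth compact quotient of $\hh^2$, every bundle $N_1^{a_1}\otimes N_2^{a_2}$
with $a_1,a_2>0$ is ample, so all positive rational ratios $d_1/d_2$ occur. On a
Hilbert modular surface in characteristic $p$, with $p$ split in $K$, the partial
Hasse invariant of weight $(p-1,0)$ vanishes along a complete curve \cite{Go}. One
bundle of eigenforms has degree zero on this curve, and the other has positive
degree.
\end{remark}

\section{The reciprocity law}\label{sec:law}

We return to $n=2$ and allow $C$ to have ends. The plan is to remove the dominant
term of $B_s$ at each end that enters $\cc$, and then to apply Stokes' theorem.

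\topic{Truncation.}
For each end $p$ of $C$, choose a horoball neighborhood
$U_p=\{\im\tau>Y_p\}/\Z$. We take these neighborhoods to have disjoint closures.
When $p$ enters a cusp, we also require that $H_{\xi_p}\circ F>T_0$ on $U_p$, which
is possible by Equation \ref{eqn:end}. Let $C_0$ be the complement in $C$ of the
sets $U_p$ with $p\to\cc$.

Define a function $\widetilde E_s$ and a one-form $\widetilde B_s$ on $C$ as
follows. On $C_0$ they are $F^*E_s$ and $F^*B_s$. On $U_p$ with $p\to\cc$ they are
\[
\widetilde E_s=F^*(E_s-H_{\xi_p}^s),\qquad
\widetilde B_s=F^*(B_s-H_{\xi_p}^s\beta_{\xi_p}).
\]
By Proposition \ref{prop:prim} and Equation \ref{eqn:dB}, on each of these pieces
\begin{equation}\label{eqn:dBt}
d\widetilde B_s=-(s-1)\,\widetilde E_s\,F^*\delta.
\end{equation}

\topic{Bounds.}
If $p$ enters a cusp, whether $\cc$ or another, then $\widetilde E_s=F^*E_s^0$ on
$U_p$. The complement of these neighborhoods has relatively compact image in $X$,
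because $F$ converges at the remaining ends. By Proposition \ref{prop:eis}, the
function $(s-1)\widetilde E_s$ is therefore bounded on $C$ uniformly in $s$, and it
tends pointwise to $1/V$.

By the Schwarz lemma, $F^*(dx_j/y_j)$ and $F^*\omega_j$ have norm at most one in
the hyperbolic metric of $C$. In particular $|\widetilde B_s|\le2\widetilde E_s$.
So for fixed $s$, the integral of $\widetilde B_s$ around a horocycle tends to zero
as the horocycle moves out any end of $C$.

\begin{proof}[Proof of Theorems \ref{thm:equal} and \ref{thm:law}]
Apply Stokes' theorem to Equation \ref{eqn:dBt} on $C_0$ and on each $U_p$ with
$p\to\cc$. The ends contribute nothing, by the last paragraph. The horocycle from
$iY_p$ to $iY_p+1$ is oriented as the boundary of $U_p$, and oppositely to the
boundary of $C_0$. Along it, the two definitions of $\widetilde B_s$ differ by
$F^*(H_{\xi_p}^s\beta_{\xi_p})$. Hence
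\[
\int_C(s-1)\,\widetilde E_s\,F^*\delta
=\sum_{p\to\cc}\int_{iY_p}^{iY_p+1}F^*(H_{\xi_p}^s\beta_{\xi_p}).
\]
Let $s\to1$. Since $C$ has finite area, dominated convergence shows that the left
side tends to $(d_1-d_2)/V$. By Proposition \ref{prop:period}, the right side tends
to $\sum_{p\to\cc}\flux(p)$. This proves Theorem \ref{thm:law}. For Theorem
\ref{thm:equal}, take $\cc$ to be a cusp that $C$ does not enter.
\end{proof}

\section{Teichm\"uller curves}\label{sec:teich}

Let $C$ be a Teichm\"uller curve generated by a holomorphic one-form with quadratic
trace field $K$. By M\"oller \cite{Mo1}, the Jacobians over $C$ have a
two-dimensional factor with real multiplication by $K$. This makes $C$ a curve on a
Hilbert modular surface $X$, with $f_1$ an isometry. The nonnegative Lyapunov
exponent of the Galois conjugate of the tautological bundle is $\lambda_2=d_2/d_1$
\cite{BM}. Theorem \ref{thm:law} now reads as follows.

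\begin{corollary}\label{cor:ly}
For every cusp $\cc$ of $X$,
\[ \lambda_2=1-\frac{V}{\area(C)}\sum_{p\to\cc}\flux(p). \]
\end{corollary}

\noindent All the terms in this sum are nonnegative. Indeed, $\im w_1=0$ because
$f_1$ is an isometry. The Schwarz lemma for
$\exp(2\pi if_2/\alpha_2)=e^{2\pi iw_2/\alpha_2}q+O(q^2)$ gives $\im w_2\ge0$.

\topic{The flux in genus two.}
We conclude by computing these terms for the Weierstrass curve $W_D$, where $D$ is
the discriminant of $K$. This curve parametrizes the genus two eigenforms for
$\sO_K$ with a double zero, and it may be disconnected. Let $h$ be the class number
of $K$, and let $\varepsilon>1$ be the fundamental unit. The Hilbert modular
surface of principally polarized abelian surfaces with multiplication by $\sO_K$
has $V=8\pi^2\zeta_K(-1)$. It has $h$ cusps, each with $u=\varepsilon^2$
\cite{vdG}.

By \cite{Mc1}, the ends of $W_D$ are described by the set $\mathcal P_D$ of integer
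triples $(b,c,e)$ with
\[ D=e^2+4bc,\qquad b,c>0,\qquad c+e<b. \]
Each triple accounts for $m=\gcd(b,c)$ ends. At each of these, the flat surface has
two cylinders, with circumferences $r=(\mu,b)$ and heights $(\mu,c)$, where
$\mu=(e+\sqrt D)/2<b$.

Use the core curves of the cylinders as $a$-cycles, and let $\Pi$ be the period
matrix. The translation $\Pi\mapsto\Pi+Q$ by a real symmetric matrix $Q$ respects
the real multiplication exactly when $\sum r_iQ_{ij}r_j'=0$, where the prime
denotes Galois conjugation. This condition is
\[ -cQ_{11}+bQ_{22}+eQ_{12}=0. \]
The lattice $M$ consists of the integer solutions, and the monodromy around the end
is the multitwist $\alpha=\operatorname{diag}(b,c)/m$. Since $D$ is fundamental,
$\gcd(m,e)=1$. So $Q\mapsto Q_{12}$ maps $M$ onto $m\Z$ with kernel $\Z\alpha$. As
the flux is nonnegative, Equation \ref{eqn:flux} becomes
\[ \flux(p)=\frac{|\lim\im\Pi_{12}|}{2m\log\varepsilon}. \]

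The stable curve at $p$ is $\PP^1$ with $t_j$ glued to $-t_j$ for $j=1,2$. Its
stable form is a multiple of $\sum_jr_jt_j\,dz/(z^2-t_j^2)$, and we may place the
double zero at $\infty$. This forces $r_1t_1+r_2t_2=0$. The limit of
$e^{2\pi i\Pi_{12}}$, or its inverse, is the cross-ratio
\[ \Big(\frac{t_2-t_1}{t_2+t_1}\Big)^2=\Big(\frac{b+\mu}{b-\mu}\Big)^2. \]
We obtain
\begin{equation}\label{eqn:fluxWD}
\flux(p)=\frac1{2\pi m\log\varepsilon}\,\log\frac{b+\mu}{b-\mu}.
\end{equation}
For $D=5$ the only triple is $(1,1,-1)$, and $(b+\mu)/(b-\mu)=\varepsilon^3$. This
gives the value $3/2\pi$ used in the introduction.

\topic{A product formula.}
Bainbridge showed that $W_D$ has orbifold Euler characteristic $-9\zeta_K(-1)$ and
$\lambda_2=1/3$ \cite{Ba}. Thus $d_1-d_2=12\pi\zeta_K(-1)$. Insert Equation
\ref{eqn:fluxWD} into Theorem \ref{thm:law}, and sum over the $h$ cusps and the
components of $W_D$. The reciprocity law then takes the form
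\[
\prod_{(b,c,e)\in\mathcal P_D}\frac{2b+e+\sqrt D}{2b-e-\sqrt D}=\varepsilon^{3h}.
\]
For example, when $D=8$ the triples are $(2,1,0)$ and $(1,1,-2)$. The two factors
are $(1+\sqrt2)^2$ and $1+\sqrt2$.

\end{document}
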